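\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharpness of the homogeneous dimension]{Sharpness of the homogeneous dimension for Schr\"odinger groups and spectral multipliers of sub-Laplacians}
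\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a space of topological dimension $d$ and homogeneous dimension $Q$. Heat kernel methods give the estimate
\[
\sup_{t\in\R}\big\|(I+|t|L)^{-\alpha}e^{itL}\big\|_{p\to p}<\infty,\qquad \alpha\ge Q\Big|\frac12-\frac1p\Big|,\quad 1<p<\infty,
\]
and a Mihlin--H\"ormander theorem with more than $Q/2$ derivatives. It has been asked whether $Q$ can always be replaced by $d$. We show that on every closed manifold of dimension $d\ge3$, and for every integer $Q>d$, there is a sub-Laplacian for which neither exponent can be lowered at all. This also happens for an equiregular structure with $d=4$ and $Q=5$. In the opposite direction, we show that these exponents are never sharp on a non-abelian stratified group: in any step, $Q$ can be replaced by $Q-1$ (up to the endpoint), and this is best possible in the class of all such groups.
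\end{abstract}

\maketitle

\section{Introduction}

The free Schr\"odinger group on $\R^n$ loses derivatives on $L^p$ when $p\neq2$. The exact loss was found by Miyachi \cite{Mi}: if $L=-\sum_j\partial_{x_j}^2$ and $1<p<\infty$, then
\begin{equation}\label{e1.1}
\big\|(I+L)^{-\alpha}e^{itL}\big\|_{p\to p}\le C(1+|t|)^\alpha,\qquad t\in\R,\quad \alpha\ge n\Big|\frac12-\frac1p\Big|,
\end{equation}
and no smaller $\alpha$ will do. The same number $n$ governs the Mihlin--H\"ormander theorem, which asks for more than $n/2$ derivatives of the multiplier.

Both results survive without a Fourier transform. Let $X$ be a metric measure space in which the volumes of balls satisfy
\begin{equation}\label{e1.2}
V(x,ar)\le Ca^nV(x,r),\qquad a\ge1,\ r>0,
\end{equation}
and let $L$ be a non-negative self-adjoint operator on $L^2(X)$ whose heat kernel obeys
\begin{equation}\label{GE}\tag{GE}
|p_t(x,y)|\le\frac{C}{V(x,\sqrt t)}\exp\Big(-c\,\frac{\dist(x,y)^2}{t}\Big).
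\end{equation}
After the non-endpoint result of Carron, Coulhon and Ouhabaz \cite{CCO}, estimate \eqref{e1.1} was proved in this generality by Chen, Duong, Li and Yan \cite{CDLY1}, who then extended it to Hardy spaces \cite{CDLY2}. Their constant depends on $X$ and $L$ only through the constants in \eqref{e1.2} and \eqref{GE}. These do not change when $L$ is multiplied by $|t|$ and the distance by $|t|^{-1/2}$. So their theorem has the scale-invariant form
\begin{equation}\label{S}
\sup_{t\in\R}\big\|(I+|t|L)^{-\alpha}e^{itL}\big\|_{p\to p}<\infty
\end{equation}
for $1<p<\infty$ and $\alpha\ge n|1/2-1/p|$.

For general multipliers, fix $\phi\in C_c^\infty(0,\infty)$ with $0\le\phi\le1$ and $\phi=1$ on $[1/2,2]$. For $q\in\{2,\infty\}$ let $\varsigma_q(L)$ be the infimum of those $\alpha$ for which
\[
\|F(L)\|_{p\to p}\le C_p\Big(\sup|F|+\sup_{R>0}\|\phi\,F(R\,\cdot)\|_{W^{\alpha,q}}\Big)
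\]
for all $1<p<\infty$ and all bounded Borel functions $F$. Thus $\varsigma_\infty(L)\le\varsigma_2(L)$. Under \eqref{e1.2} and \eqref{GE} one has $\varsigma_\infty(L)\le n/2$; see Duong, Ouhabaz and Sikora \cite{DOS}.

These general theorems are called sharp because they are sharp on $\R^n$. Whether $n$ is the right dimension for the main non-elliptic examples is another matter. By a \emph{sub-Laplacian} on a closed connected $d$-manifold $M$ with a smooth positive measure we mean an operator $L=\sum_jX_j^*X_j$, where the $X_j$ are finitely many smooth real vector fields satisfying H\"ormander's condition. Let $D_x^l$ be the span at $x$ of their brackets of length at most $l$, with $D_x^0=0$, and put
\[
Q(x)=\sum_{l\ge0}(d-\dim D^l_x),\qquad Q=\max_{x\in M}Q(x).
\]
We call $Q$ the \emph{homogeneous dimension}, and we call $L$ \emph{equiregular} if each $\dim D_x^l$ is constant. With the control distance, \eqref{GE} holds and $Q$ is the smallest exponent in \eqref{e1.2}. The same is true for a homogeneous sub-Laplacian on a stratified group. In both cases $Q>d$ unless $L$ is elliptic.

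For elliptic operators on closed manifolds the threshold is $d/2$, by Seeger and Sogge \cite{SS}. On stratified groups the bound $\varsigma_2(L)\le Q/2$ is due to Christ \cite{Ch} and to Mauceri and Meda \cite{MaMe}. Hebisch \cite{He} and M\"uller and Stein \cite{MS} discovered that on the Heisenberg groups the true value is $d/2$. That value has since been found for further two-step groups \cite{MM1}, for $SU(2)$ \cite{CS}, for planar Grushin operators of any step \cite{DM} and for the Engel group \cite{HY}, among others. Martini and M\"uller \cite{MM2} proved $d/2\le\varsigma_2(L)<Q/2$ on all two-step groups, and asked whether this extends to higher step. Martini, M\"uller and Nicolussi Golo \cite{MMN} proved $\varsigma_\infty(L)\ge d/2$ for every sub-Laplacian, and asked whether this necessary condition is also essentially sufficient.

In this paper we answer both questions. The answer to the second is negative, by the largest margin that the general theorems allow.

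\begin{thm}\label{th1.1}
{\rm(a)} Let $M$ be a closed connected manifold of dimension $d\ge3$ with a smooth positive measure, and let $Q>d$ be an integer. There is a sub-Laplacian $L$ on $M$ of homogeneous dimension $Q$ such that, for $1<p<\infty$,
\begin{equation}\label{e1.4}
\text{estimate \eqref{S} holds if and only if }\ \alpha\ge Q\Big|\frac12-\frac1p\Big|,
\end{equation}
and
\begin{equation}\label{e1.5}
\varsigma_\infty(L)=Q/2.
\end{equation}

{\rm(b)} There is an equiregular sub-Laplacian on a closed manifold, with $d=4$ and $Q=5$, which satisfies \eqref{e1.4} and \eqref{e1.5}.
\end{thm}

The answer to the first question is positive, with a gain that does not depend on the group. Let $G$ be a stratified group with Lie algebra $\g=\g_1\oplus\dots\oplus\g_r$, $r\ge2$. For $\mu\in\g_r^*$ define
\[
J_\mu:\g_1\to\g_{r-1}^*,\qquad \langle J_\mu a,Y\rangle=\mu([a,Y]).
\]

\begin{thm}\label{th1.2}
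Let $L$ be a homogeneous sub-Laplacian on a non-abelian stratified group of homogeneous dimension $Q$. Then
\[
\varsigma_2(L)\le\frac{Q-1}{2}.
\]
More precisely, if $\sup_{R>0}\|\phi\,F(R\,\cdot)\|_{W^{\alpha,2}}<\infty$ for some $\alpha>(Q-1)/2$, then $F(L)$ is of weak type $(1,1)$ and is bounded on $L^p$ for $1<p<\infty$. Estimate \eqref{S} holds for $1\le p\le\infty$ and $\alpha>(Q-1)|1/2-1/p|$.

If $J_\mu$ has the same rank for all $\mu\ne0$, then $Q-1$ can be replaced by $Q-\dim\g_r$ throughout.
\end{thm}

\begin{rem}
(i) By Theorem~\ref{th1.1}(a), there is no multiplier theorem for sub-Laplacians in terms of $d$ alone, even on $S^3$. In part (b) every tangent cone is $\R\times\HH$, with $\HH$ the three-dimensional Heisenberg group, and the threshold on that group is $2$. So, unlike in the elliptic case, the threshold on a closed manifold need not be that of its tangent cones.

(ii) On a closed manifold it is the form \eqref{S} that has to be tested. Indeed, $(I+L)^{-\alpha}$ maps $L^p$ to $L^2$ when $p\le2$ and $2\alpha>Q(1/p-1/2)$, which already bounds $(I+L)^{-\alpha}e^{itL}$ on $L^p(M)$. For the operators of Theorem~\ref{th1.1}, Proposition~\ref{pr3.3} shows that this trivial exponent cannot be lowered either, if the bound is to be uniform for $|t|\le1$.

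(iii) The Heisenberg groups have $d=Q-1$, so no larger gain holds on all groups in Theorem~\ref{th1.2}. The uniform gain is new in step two as well. In higher step, improvements on $Q/2$ were known for particular groups \cite{HZ,Ma,HY}. For two-step groups of constant rank, the last assertion and \cite{MMN} give $\varsigma_2(L)=d/2$. We do not determine the threshold on a general stratified group.

(iv) The proof of Theorem~\ref{th1.1} follows a wave of frequency $\lambda$ which starts, roughly, in one control ball of radius $1/\lambda$. It runs along a closed horizontal curve whose return map is a dilation, and then along a second closed curve with hyperbolic behaviour. After a distance of order $\log\lambda$ it occupies a set of nearly unit volume, and the length of the journey costs only a logarithm in the multiplier. That waves can travel along abnormal curves is known from Savale \cite{Sa} and from Colin de Verdi\`ere and Letrouit \cite{CL}. The first half of our model is of the type studied on solvable groups by Martini, Ottazzi and Vallarino \cite{MOV}, and spreading in logarithmic time near unstable orbits is familiar in semiclassical analysis \cite{CR}.

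(v) The proof of Theorem~\ref{th1.2} starts by comparing left- and right-invariant derivatives, as in \cite{HZ,Ma}. Like \cite{MM2}, it uses elementary bounds for algebraic functions of $\mu$. We combine these with an inequality for horizontal paths (Lemma~\ref{le5.2}), which removes the need for formulas for kernels or eigenfunctions.
\end{rem}

Section 2 collects known facts and a stationary phase lemma. Section 3 turns approximate solutions in a tube into lower bounds for $e^{itL}$. Theorems~\ref{th1.1} and~\ref{th1.2} are proved in Sections 4 and 5. In Section 6 we apply the lower bound to explicit real-analytic operators on the three-torus and to Hopf manifolds of any step.

\section{Notations and preliminaries}

We write $D_z=-i\nabla_z$ and $\langle v\rangle=(1+|v|^2)^{1/2}$.

\subsection{Sub-Laplacians on closed manifolds}
The bound \eqref{GE} is due to Jerison and S\'anchez-Calle \cite{JS}. By Nagel, Stein and Wainger \cite{NSW}, for small $r$ the volume $V(x,r)$ is comparable to a finite sum $\sum_I|\Delta_I(x)|r^{|I|}$. Here $I$ runs over $d$-tuples of brackets, $\Delta_I$ is their determinant and $|I|$ is their total length. The least $|I|$ with $\Delta_I(x)\neq0$ is $Q(x)$. By compactness the terms with $|I|\le Q$ dominate the others, so $Q$ is the smallest exponent in \eqref{e1.2}.

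Consequently \cite{CDLY1} and \cite{DOS} give the sufficiency in \eqref{e1.4} and the upper bound in \eqref{e1.5} for every sub-Laplacian. The multiplier theorem also gives
\begin{equation}\label{e2.1}
\|(I+|t|L)^\alpha\phi(L/\lambda^2)\|_{p\to p}\le C(1+|t|\lambda^2)^\alpha,\qquad 1<p<\infty .
\end{equation}

\subsection{Stratified groups}
We identify $G$ with $\g$ by the exponential map and write $x=(x_1,\dots,x_r)$ with $x_j\in\g_j$. The dilations are $\delta_a$, the control distance from the identity is $|x|$, and $\|\cdot\|$ denotes Euclidean norms on the layers and their duals. The operator $L$ is minus the sum of the squares of an orthonormal basis of $\g_1$, acting as left-invariant vector fields. We write $F(L)f=f*K_F$. We use two standard facts.
\begin{itemize}
\item[(K1)] The map $F\mapsto K_F$ is continuous from $\mathcal S(\R)$ to $\mathcal S(G)$ (Hulanicki \cite{Hu}).
\item[(K2)] For $F$ supported in a fixed compact subset of $(0,\infty)$ and every integer $a\ge0$, we have $\|(1+|x|)^aK_F\|_2\le C_a\|F\|_{C^{a+1}}$ (see \cite{Ch} or \cite[Lemma 4.3]{DOS}).
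\end{itemize}

\subsection{A stationary phase bound}

\begin{lemma}\label{le2.1}
Let $\Omega\subset\R^m$ be open and convex, let $\Phi\in C^\infty(\Omega)$ be real, let $a\in C_c^\infty(\Omega)$, and let $\Lambda,K\ge1$. Suppose that on $\Omega$
\[
\nabla^2\Phi\le-\Lambda I,\qquad |\partial^\beta\Phi|\le K\Lambda\quad(2\le|\beta|\le m+2),\qquad|\partial^\beta a|\le K\quad(|\beta|\le m+1).
\]
Then $\big|\int e^{i\Phi}a\big|\le C_mK^{m+2}\Lambda^{-m/2}$.
\end{lemma}

\begin{proof}
A dilation by $\Lambda^{1/2}$ reduces us to $\Lambda=1$. The operator $\langle\nabla\Phi\rangle^{-2}(1-i\nabla\Phi\cdot\nabla)$ fixes $e^{i\Phi}$. Integrating by parts with it $m+1$ times bounds the integral by $C_mK^{m+2}\int_\Omega\langle\nabla\Phi\rangle^{-m-1}$. The last integral is at most $C_m$, because $\nabla\Phi$ is injective on $\Omega$ and $|\det\nabla^2\Phi|\ge1$.
\end{proof}

\section{Lower bounds from beams in a tube}

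Let $L$ be a sub-Laplacian on a closed $d$-manifold $M$, and let $B_r$ be the ball of radius $r$ about $0$ in $\R^{d-1}$. A \emph{tube} is a smooth map $\Theta:\R\times B_{r_0}\to M$ whose derivatives of each positive order are bounded and whose differential has a bounded inverse. It need not be injective. By the inverse function theorem we may, and always do, take $r_0\le1/2$ so small that $\Theta$ is injective on every slab $(s-r_0,s+r_0)\times B_{r_0}$.

Let $A(s)=\diag(A_1(s),\dots,A_{d-1}(s))$, where $A_j>0$ and the derivatives of $\log A_j$ of each positive order are bounded. We write $Z=A(s)z$ and call $(s,z)\mapsto\Theta(s,A(s)z)$ the \emph{moving coordinates}.

\begin{definition}
Let $Y_j$ be smooth real vector fields on $\R^{d-1}_z$, depending smoothly on $s$. Assume that their coefficients, when written in the variable $Z$, are bounded with all derivatives on $\R\times B_{r_0}$. We say that $L$ is \emph{modelled on}
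\[
\cL=-\partial_s^2+\sum_jY_j^*Y_j
\]
if $L$ and $\cL$ have the same principal symbol in the moving coordinates. The adjoints in $\cL$ refer to Lebesgue measure.
\end{definition}

Assume this from now on. The measure of $M$ pulls back to $m\,ds\,dz$, where $m=m_0(s,Z)\det A(s)$ and $\log m_0$ is bounded with all its derivatives. We have
\[
m^{1/2}Lm^{-1/2}=\cL-m^{-1/2}(\cL m^{1/2}),
\]
since both sides are real, symmetric for Lebesgue measure, have the same principal symbol and annihilate $m^{1/2}$. The last term is a bounded potential.

Fix $\beta\in C_c^\infty(B_{r_0})$ with $0\le\beta\le1$ and $\beta=1$ on $B_{r_0/2}$. If $u(s,z)$ is supported in $|s-s'|<r_0$ for some $s'$, let $\cU u$ be the function on $M$ given by $m^{-1/2}\beta(Z)u$ on the image of that slab and by zero elsewhere. Then $\|\cU u\|_2\le\|u\|_2$ and, with $\mathcal E=\{r_0/2\le|Z|\le r_0\}$,
\begin{equation}\label{e3.1}
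\|L\cU u-\cU\cL u\|_2\le C\Big(\|u\|_2+\|\partial_su\|_{L^2(\mathcal E)}+\sum_j\|Y_ju\|_{L^2(\mathcal E)}\Big).
\end{equation}

In Sections 3, 4 and 6, $\delta>0$ is small and fixed, $\lambda\to\infty$, and
\[
\eps=\lambda^{-\delta},\qquad\nu=\eps\lambda,\qquad E=\lambda+\nu E',\quad 0\le E'\le1 .
\]
Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $\delta$ but not on $\lambda$. We write $a\lessapprox b$ if $a\lesssim\eps^{-C_0}b$ with $C_0$ independent of $\delta$. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$.

\begin{definition}\label{de3.2}
The model \emph{carries beams of dimension $n$} if the following holds for all small $\delta$ and large $\lambda$. There are numbers $s_0\le0\le s_1$ with $T:=s_1-s_0\sim\log\lambda$, a function $h(z)$, and functions $\Psi_E(s,z)$, smooth in $(E,s,z)$ for $s_0-1\le s\le s_1+1$, such that, uniformly in $E$ and $s$:
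\begin{itemize}
\item[(B1)] $\Psi_E(s_0)=h$, $\|\Psi_E(s)\|_2=1$, and
\[
\|(\partial_s-iE)\Psi_E(s)\|_2+\|(\cL-E^2)\Psi_E(s)\|_2\lesssim\nu;
\]
\item[(B2)] the $L^2$ norms of $\Psi_E(s)$ and $\nabla_z\Psi_E(s)$ on $\{|A(s)z|\ge r_0/2\}$ are negligible;
\item[(B3)] $(\det A(s_0))^{1/2}\|h\|_1\lessapprox\lambda^{-(n-1)/2}$;
\item[(B4)] with $t=T/(2\lambda)$, for $|s-s_1|\le1$, all $z$, and $\theta$ in a bounded subset of $C_c^\infty(0,1)$,
\[
(\det A(s_1))^{-1/2}\Big|\int\theta(E')\,e^{-itE^2}\Psi_E(s,z)\,dE\Big|\lessapprox\lambda^{1/2}.
\]
\end{itemize}
\end{definition}

Condition (B1) asks for little accuracy. In particular, we shall not have to solve transport equations.

\begin{prop}\label{pr3.3}
Suppose that the model carries beams of dimension $n$. Then for $1\le p\le2$ and $t=T/(2\lambda)$,
\begin{equation}\label{e3.2}
\|e^{-itL}\phi(L/\lambda^2)\|_{p\to p}\gtrapprox\lambda^{n(1/p-1/2)}.
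\end{equation}
Consequently, \eqref{S} with $1<p<\infty$ implies $\alpha\ge n|1/2-1/p|$, and $\varsigma_\infty(L)\ge n/2$.
\end{prop}

\begin{proof}
\emph{Step 1: propagation at one energy.} Let $\chi\in C_c^\infty(-r_0/2,r_0/2)$ equal $1$ near $0$. Put
\[
L_E=\frac{L-E^2}{2E},\qquad u_E(\tau)=\cU\big[\chi(s-s_0-\tau)\Psi_E\big],\qquad 0\le\tau\le\tau_E:=2Et=T+\eps TE'.
\]
By (B1), $(\cL-E^2)(\chi\Psi_E)=-2iE\chi'\Psi_E+O_{L^2}(\nu)$. By (B1) and (B2), the right side of \eqref{e3.1} is $O(\nu)$ for $u=\chi\Psi_E$. Here we use that the coefficients of $Y_j$ are $O(\lambda^C)$ on $\mathcal E$ when $|s|\lesssim\log\lambda$. Hence
\[
\|i\partial_\tau u_E-L_Eu_E\|_2\lesssim\eps,\qquad\|L_Eu_E\|_2\lesssim1 .
\]
Define
\[
g_E=e^{-itE^2}u_E(\tau_E),\qquad r_E=e^{itL}g_E-u_E(0)=e^{i\tau_EL_E}u_E(\tau_E)-u_E(0).
\]
Duhamel's formula gives $\|r_E\|_2\lesssim\eps T$, and also $\|L_Er_E\|_2\lesssim1$. By interpolation,
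\begin{equation}\label{e3.3}
\|\langle L_E\rangle^{3/4}r_E\|_2\lesssim(\eps T)^{1/4}.
\end{equation}

\emph{Step 2: the initial datum.} Let $\kappa=c/\nu$ with a small constant $c>0$, and put
\[
f_0=\cU\big[\kappa^{-1}\mathbf 1_{[s_0,s_0+\kappa]}(s)\,e^{i\lambda(s-s_0)}h(z)\big],\qquad f=\phi(L/\lambda^2)f_0 .
\]
Then $\|f_0\|_2\lesssim\nu^{1/2}$, and $\|f_0\|_1\lessapprox\lambda^{(1-n)/2}$ by (B3). Therefore
\begin{equation}\label{e3.4}
\|f_0\|_p\lessapprox\lambda^{1/2-n(1/p-1/2)}.
\end{equation}
By (B1), $\|e^{-i\lambda(s-s_0)}\Psi_E(s)-h\|_2\lesssim\nu|s-s_0|$. With (B2), this gives $|\langle f_0,u_E(0)\rangle-1|\le1/4$ if $c$ is small. Moreover,
\[
\|(I-\phi(L/\lambda^2))u_E(0)\|_2\lesssim\lambda^{-1}\|L_Eu_E(0)\|_2\lesssim\lambda^{-1}.
\]
Thus $\operatorname{Re}\langle f,u_E(0)\rangle\ge1/2$ for large $\lambda$.

\emph{Step 3: superposition.} For $v\ge0$ we have $|v^2-E^2|/(2E)\ge|v-E|/2$. The spectral theorem then gives $\int\|\langle L_E\rangle^{-3/4}f\|_2^2\,dE\lesssim\|f\|_2^2\lesssim\nu$. By \eqref{e3.3} and the Cauchy--Schwarz inequality,
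\[
\int_\lambda^{\lambda+\nu}|\langle f,r_E\rangle|\,dE\lesssim\nu(\eps T)^{1/4}=o(\nu).
\]
Fix a nonzero $\theta_0\ge0$ in $C_c^\infty(0,1)$ and let $g=\int\theta_0(E')g_E\,dE$. It follows that
\[
|\langle e^{-itL}f,g\rangle|=\Big|\int\theta_0(E')\,\langle f,u_E(0)+r_E\rangle\,dE\Big|\gtrsim\nu .
\]
All the $g_E$ come from the single slab $|s-s_1|<r_0$. Applying (B4) with $\theta(E')=\theta_0(E')\chi(s-s_1-\eps TE')$, we get $\|g\|_\infty\lessapprox\lambda^{1/2}$. Since $M$ has finite measure,
\[
\|e^{-itL}f\|_p\gtrsim\|e^{-itL}f\|_1\gtrapprox\lambda^{1/2}.
\]
Together with \eqref{e3.4}, this proves \eqref{e3.2}.

\emph{Step 4: the exponents.} If \eqref{S} holds with $1<p\le2$, then by \eqref{e2.1} the left side of \eqref{e3.2} is $O((\lambda\log\lambda)^\alpha)$. Hence $\alpha\ge n(1/p-1/2)-C_0\delta$, and we let $\delta\to0$. The case $p>2$ follows by duality. Finally, the functions $F(v)=(1+|t|v)^{-\alpha}e^{itv}$ satisfy $\sup_{t,R}\|\phi\,F(R\,\cdot)\|_{W^{\alpha',\infty}}<\infty$ for $\alpha'<\alpha$. So $\alpha>\varsigma_\infty(L)$ implies \eqref{S} for all $1<p<\infty$, and letting $p\to1$ gives $\alpha\ge n/2$.
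\end{proof}

The beams of Section 4 have the form
\begin{equation}\label{e3.5}
\Psi_E(s)=e^{iS(s,E,D_z)}h,\qquad h(z)=(\det R)^{1/2}h_0(Rz).
\end{equation}
Here $h_0$ is a fixed Schwartz function with $\|h_0\|_2=1$, $R=\diag(R_j)$ with $1\le R_j\le\lambda$, and $S$ is real and vanishes at $s=s_0$. We write $\zeta$ for the frequency and $\zeta'=R^{-1}\zeta$. Condition (B3) then reads
\begin{equation}\label{e3.6}
\det A(s_0)/\det R\lessapprox\lambda^{-(n-1)},
\end{equation}
and (B2) is checked as follows.

\begin{lemma}\label{le3.4}
Suppose that for each $j$ and each $l\ge1$ we have $|\partial_{\zeta_j'}^lS|\lesssim\Lambda_j(s)\langle\zeta'\rangle^{C_l}$ for $\zeta'\in\supp\widehat{h_0}$, where $A_j(s)(1+\Lambda_j(s))/R_j\lesssim\eps^{1/2}$. Then {\rm(B2)} holds.
\end{lemma}

\begin{proof}
Plancherel's theorem gives $\|(R_jz_j)^l\Psi_E(s)\|_2\lesssim(1+\Lambda_j(s))^l$. Hence $\|Z_j^l\Psi_E(s)\|_2\lesssim\eps^{l/2}$ for every $l$. The same bound holds for $R_i^{-1}\partial_{z_i}\Psi_E$, which is obtained by replacing $h_0$ with $\partial_ih_0$. Now apply Chebyshev's inequality.
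\end{proof}

\section{Proof of Theorem~\ref{th1.1}}

By Section 2.1 and Proposition~\ref{pr3.3}, it is enough to construct a sub-Laplacian of homogeneous dimension $Q$ with a model that carries beams of dimension $Q$. Let $k=Q-d$, so that $k=1$ in part (b). Fix a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[1,\infty)$. In both parts we take
\begin{equation}\label{e4.1}
\rho=\nu^{1/(k+1)},\qquad e^{s_0}=\rho/\nu,\qquad e^{s_1}=\eps\rho .
\end{equation}
For small $\delta$, each of $-s_0$, $s_1$ and $T$ is comparable to $\log\lambda$.

\subsection{Part (a): the operator}
Write $z=(x,y,w)\in\R\times\R\times\R^{d-3}$, where $w$ is absent if $d=3$. We use
\begin{equation}\label{e4.2}
\cL=-\partial_s^2-e^{-2s}\partial_x^2-\vartheta^2e^{-2s}x^{2k}\partial_y^2-(1-\vartheta)^2\partial_y^2-\sum_i\partial_{w_i}^2
\end{equation}
and $A(s)=\diag(e^s,e^{(k+1)s\vartheta(s)},1,\dots,1)$. The operator $\cL$ is elliptic except where $x=0$ and $\vartheta=1$. At such points $\partial_y$ is obtained from a bracket of length $k+1$. So its fields satisfy H\"ormander's condition with $Q(\cdot)\le d+k=Q$. We shall wind the two ends of this model around two closed curves.

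Inside a coordinate ball of $M$ choose two disjoint open solid tori, and identify them with
\[
N_-=(\R/\Z)\times\R^{d-1},\qquad N_+=(\Sigma/\Z)\times\R^{d-2},\qquad\Sigma=\{v\in\mathbb C:0<\operatorname{Im}v<\pi\}.
\]
On $N_-$, with coordinates $(s,X,Y,W)$, let $H_-$ be the sum of the squares of the symbols of the fields
\[
\partial_s+X\partial_X+(k+1)Y\partial_Y,\qquad\partial_X,\qquad X^k\partial_Y,\qquad\partial_{W_i}.
\]
For these fields $Q(\cdot)$ equals $Q$ on $\{X=0\}$ and $d$ elsewhere. On $N_+$, let $H_+$ be dual to the product of the hyperbolic metric $|dv|^2/\sin^2(\operatorname{Im}v)$ and the Euclidean metric. Define
\begin{align*}
\Theta_-(s,Z)&=\big(s,\,Z_1,\,Z_2+e^{(k+1)s},\,Z_3,\dots,Z_{d-1}\big)\in N_-,&&s\le-1,\\
\Theta_+(s,Z)&=\big(s+\log\big(e^{-s}-(Z_1+i)^{-1}\big),\,Z_2,\dots,Z_{d-1}\big)\in N_+,&&s\ge2 .
\end{align*}
For small $|Z|$ these maps satisfy the bounds required of a tube. In the moving coordinates they pull $H_\pm$ back to the symbol of \eqref{e4.2}. For $\Theta_-$ this is a direct computation. For $\Theta_+$, the first component is $\log(1-(x+ie^{-s})^{-1})$, which is an isometry from the metric $ds^2+e^{2s}dx^2$ onto $\Sigma$.

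The curves $\Theta_\pm(s,0)$ are injective. As $s\to\pm\infty$ they spiral towards closed curves $\Gamma_\pm$, which they do not meet. Since $d\ge3$, we can join them to obtain an injective immersed curve $c:\R\to M$ in the coordinate ball which avoids $\Gamma_\pm$. Extend the frames $\partial_{Z_j}\Theta_\pm(s,0)$ to a frame $e_j(s)$ transverse to $c$. This is possible after reversing, if necessary, the orientation of the identification of $N_+$. Patch the map $c(s)+\sum_jZ_je_j(s)$ to $\Theta_\pm$ with cutoffs in $s$. The maps agree to first order at $Z=0$, so for small $r_0$ we obtain a tube $\Theta$ with $\Theta=\Theta_\pm$ for large $\pm s$.

The set $\Gamma=\Gamma_-\cup c(\R)\cup\Gamma_+$ is compact. Cover $M$ by open sets of three kinds, each carrying a symbol:
\begin{itemize}
\item neighbourhoods of $\Gamma_\pm$ that meet $c(\R)$ only where $\Theta=\Theta_\pm$, with $H_\pm$;
\item small neighbourhoods of the points $c(s)$, each meeting $\Gamma$ in a single short arc, with the symbol of $\cL$ transported by the moving coordinates;
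\item the set $M\setminus\Gamma$, with a Riemannian symbol.
\end{itemize}
Any two of these symbols agree near every point of $\Gamma$ where both are defined. Each is a sum of squares of fields with $Q(\cdot)\le Q$. Choose finitely many smooth functions $\chi_i$, compactly supported in sets of the cover, with $\sum_i\chi_i^2=1$. Let $L$ be the sub-Laplacian formed from the products of each $\chi_i$ with the fields on the corresponding set.

At every point some $\chi_i$ is nonzero, so H\"ormander's condition holds and $Q(\cdot)\le Q$. Equality holds on $\Gamma_-$. The symbol of $L$ is the prescribed one near every point of $\Gamma$. Hence, after decreasing $r_0$, $L$ is modelled on \eqref{e4.2}. Indeed, for large $\pm s$ the tube lies where the symbol is $H_\pm$, and for the remaining $s$ we use compactness.

\subsection{Part (a): the beams}
Let $\varphi\in\mathcal S(\R)$ be the ground state of $-\partial_x^2+x^{2k}$, with eigenvalue $c_0$. Let $(\eta,\omega)$ be dual to $(y,w)$. In \eqref{e3.5} take $R=\diag(\rho,\nu,\dots,\nu)$ and
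\[
h_0(z)=\iint e^{i(y\eta+w\cdot\omega)}\varphi(\eta^{1/(k+1)}x)\,b(\eta,\omega)\,d\eta\,d\omega,\qquad b\in C_c^\infty\big(\{1<\eta<2,\ |\omega|<1\}\big).
\]
Since $\nu=\rho^{k+1}$, we have $(D_x^2+x^{2k}D_y^2)h=c_0D_y^{2/(k+1)}h$. Put
\[
S=\int_{s_0}^s\sqrt{E^2-q(\sigma)}\,d\sigma,\qquad q(s)=c_0\vartheta^2e^{-2s}\eta^{2/(k+1)}+(1-\vartheta)^2\eta^2+|\omega|^2 .
\]
By \eqref{e4.1}, $q=\nu^2\tilde q$, where
\[
\tilde q=c_0\vartheta^2e^{-2(s-s_0)}(\eta')^{2/(k+1)}+(1-\vartheta)^2(\eta')^2+|\omega'|^2
\]
is bounded with all derivatives for $s\ge s_0-1$, $1<\eta'<2$ and $|\omega'|<1$. Hence $\partial_sS-E$ and $\partial_s^2S$ are $O(\eps^2\lambda)$, and
\begin{equation}\label{e4.3}
S=E(s-s_0)-\frac{\eps^2\lambda}2\int_{s_0}^s\tilde q\,d\sigma+O(\eps^3\lambda T).
\end{equation}
The same bound holds for all derivatives of the error in $(E',\eta',\omega')$.

As $S$ depends on the frequency only through $(\eta,\omega)$,
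\[
(\cL-E^2)\Psi_E=-i(\partial_s^2S)(D_z)\Psi_E-(1-\vartheta^2)e^{-2s}\partial_x^2\Psi_E .
\]
The last term vanishes for $s\le0$ and has norm $O(\rho^2)=O(\nu)$ for $s\ge0$. This proves (B1). Condition (B2) follows from Lemma~\ref{le3.4} with $\Lambda_1=0$ and $\Lambda_j=\eps^2\lambda T$ for $j\ge2$, because $A_1\lesssim\eps\rho$ and $A_j\lesssim1$ for $j\ge2$. Next,
\[
\frac{\det A(s_0)}{\det R}=\frac{(\rho/\nu)^{k+2}}{\rho^{k+2}\nu^{d-3}}=\nu^{-(Q-1)},
\]
which is \eqref{e3.6} with $n=Q$.

The integral in (B4) equals $\nu(\det R)^{1/2}$ times an oscillatory integral in the $d-1$ variables $(E',\eta',\omega')$. Its amplitude $\theta(E')\varphi((\eta')^{1/(k+1)}\rho x)b(\eta',\omega')$ has derivatives bounded uniformly in $x$. Its phase is $\Phi=-tE^2+S+\nu(y\eta'+w\cdot\omega')$. By \eqref{e4.3}, for $|s-s_1|\le1$,
\[
\nabla^2\Phi=-\eps^2\lambda\big(\diag(T,s_1,T,\dots,T)+O(1)\big),
\]
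and the higher derivatives are $O(\eps^2\lambda T)$. Lemma~\ref{le2.1} applies with $\Lambda=\eps^2\lambda$ and $K\sim T$. As $\det A(s_1)=\eps\rho$, the left side of (B4) is
\[
\lessapprox(\eps\rho)^{-1/2}\,\nu\,(\rho\nu^{d-2})^{1/2}\,\lambda^{-(d-1)/2}\lessapprox\lambda^{1/2}.
\]
This proves part (a).

\subsection{Part (b): the operator}
Realise $\HH$ as $\R^3$, with points $z=(x_1,x_2,y)$ and product
\[
z\tilde z=(x_1+\tilde x_1,\ x_2+\tilde x_2,\ y+\tilde y+x_1\tilde x_2).
\]
The fields $X_1=\partial_{x_1}$ and $X_2=\partial_{x_2}+x_1\partial_y$ are left-invariant. Put
\[
A(s)=\diag\big(a(s),\,e^s,\,a(s)e^s\big),\qquad a(s)=e^{(2\vartheta(s)-1)s}.
\]
Each $A(s)$ is an automorphism of $\HH$. Let $c:\R\to\HH$ be a smooth injective curve, avoiding $(0,0,0)$ and $(0,0,-1)$, with
\[
c(s)=(0,0,e^{2s})\quad(s\le-1),\qquad c(s)=(e^{-s},0,-1)\quad(s\ge2).
\]
Choose a lattice $\mathcal Z\subset\HH$ so sparse that a neighbourhood of the closure of $c(\R)$ embeds in $\mathcal Z\backslash\HH$. Let
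\[
M=(\R/\Z)\times(\mathcal Z\backslash\HH),\qquad\Theta(s,Z)=(s,\,c(s)Z).
\]
Then $\Theta$ is a tube. The field $\partial_s$ of the moving coordinates is mapped to
\[
\partial_s+x_1\partial_{x_1}+x_2\partial_{x_2}+2y\partial_y\quad(s\le-1),\qquad\partial_s-x_1\partial_{x_1}+x_2\partial_{x_2}\quad(s\ge2).
\]
These expressions define smooth fields near the two closed curves $(\R/\Z)\times\{(0,0,0)\}$ and $(\R/\Z)\times\{(0,0,-1)\}$ on which the core of the tube accumulates. Use a cover as in Section 4.1, with the field $\partial_s$ on the set of the third kind, and an ordinary partition of unity. We obtain a field $X_0=\partial_s+V$ on $M$, with $V$ tangent to the second factor, which equals $\partial_s$ in the moving coordinates once $r_0$ is small.

Let $L=\sum_{j=0}^2X_j^*X_j$. The fields $X_0,X_1,X_2,[X_1,X_2]$ form a frame of $M$, so $L$ is equiregular with $d=4$ and $Q=5$. Its tangent cones have layers of dimensions $3$ and $1$, and are therefore $\R\times\HH$. It is modelled on
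\[
\cL=-\partial_s^2-a(s)^{-2}X_1^2-e^{-2s}X_2^2 .
\]

\subsection{Part (b): the beams}
Let $\zeta=(\xi_1,\xi_2,\eta)$. Now $\rho^2=\nu$. In \eqref{e3.5} take $R=\diag(\rho,\rho,\nu)$ and
\[
h_0(z)=\iint e^{i(x_2\xi_2+y\eta)}e^{-(\xi_2+\eta x_1)^2/(2\eta)}\,b(\xi_2,\eta)\,d\xi_2\,d\eta,\qquad b\in C_c^\infty\big((-1,1)\times(1,2)\big).
\]
Then $-(X_1^2+X_2^2)h=D_yh$. For $s\ge1$ the tube contracts the $x_1$ direction, and the beam has to spread in that direction by dispersion. To describe this, choose a real $\Xi_0\in C_c^\infty(\R^2)$ such that $\Xi(u,\kappa)=u^2\,\Xi_0(u,\kappa)$ satisfies
\[
\partial_u\Xi=-\frac{u}{1+\sqrt{1-u^2-\kappa^2}},\qquad|u|,|\kappa|\le\frac12 .
\]
Then $\Xi_0(0,0)=-1/4$, and on the same square
\begin{equation}\label{e4.4}
(1+u\,\partial_u\Xi)^2+u^2+\kappa^2(\partial_u\Xi)^2=1 .
\end{equation}
With $u=e^s\xi_1/E$ and $\kappa=\eta/E$, let $S=S_1+S_2$, where
\[
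S_1=\int_{s_0}^s\sqrt{E^2-\vartheta(\sigma)e^{-2\sigma}\eta}\;d\sigma,\qquad S_2=(1-\vartheta(s))\,E\,\Xi(u,\kappa).
\]

Since $e^{-2s_0}\eta=\nu^2\eta'$, Taylor's formula gives
\begin{equation}\label{e4.5}
S_1=E(s-s_0)-\frac{c_1\eps^2\lambda\,\eta'}{2(1+\eps E')}-\frac{c_2\eps^4\lambda\,(\eta')^2}8+O(\eps^5\lambda),
\end{equation}
with $c_j=\int_{s_0}^s\vartheta^je^{-2j(\sigma-s_0)}d\sigma$. The same bound holds for derivatives of the error in $(E',\eta')$. Put $\ell=e^s\rho/\lambda=\eps^2e^{s-s_1}$, so that $\lambda\ell^2=\eps e^{2s}$. Then
\begin{equation}\label{e4.6}
S_2=(1-\vartheta)\,\lambda\ell^2\,\frac{(\xi_1')^2}{1+\eps E'}\;\Xi_0\Big(\frac{\ell\xi_1'}{1+\eps E'},\frac{\eps\eta'}{1+\eps E'}\Big).
\end{equation}
In checking (B1) we ignore powers of $\langle\xi_1'\rangle$, which are absorbed by $\widehat{h_0}$. With this convention, $S_2$ and its derivatives in $(s,\zeta')$ are $O(\lambda\ell^2)$, while $\partial_sS-E$ and $\partial_s^2S$ are $O(\eps^2\lambda)$. It remains to estimate $(\cL-E^2)\Psi_E$.

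\smallskip\noindent
{\bf Case 1.} $s\le0$. Here $S=S_1$ and $(\cL-E^2)\Psi_E=-i(\partial_s^2S)(D_z)\Psi_E$, which is $O(\nu)$.

\smallskip\noindent
{\bf Case 2.} $0\le s\le1$. Here $\lambda\ell^2\sim\eps$, so $(\partial_sS)^2-E^2=O(\nu)$. The operator $e^{iS_1(D_z)}$ commutes with $X_1$ and $X_2$, and $e^{iS_2(D_z)}h$ is the normalised $R$-dilate of a function in a bounded subset of $\mathcal S$. Hence $\|X_j^2\Psi_E\|_2\lesssim\rho^2=\nu$.

\smallskip\noindent
{\bf Case 3.} $s\ge1$. On the Fourier side $-iX_2$ becomes $\mathcal Y=\xi_2+i\eta\partial_{\xi_1}=\rho(\xi_2'+i\eta'\partial_{\xi_1'})$. We have $\partial_sS=E(1+u\,\partial_u\Xi)$ and $e^{-iS}\mathcal Ye^{iS}=\mathcal Y-e^s\gamma$, where $\gamma=E\kappa\,\partial_u\Xi$. So the Fourier transform of $(\cL-E^2)\Psi_E$ is $e^{iS}$ times
\begin{multline*}
E^2\big[(1+u\,\partial_u\Xi)^2+u^2+\kappa^2(\partial_u\Xi)^2-1\big]\widehat h\\
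-i(\partial_s^2S)\widehat h+e^{-2s}\mathcal Y^2\widehat h-e^{-s}(\mathcal Y\gamma+\gamma\mathcal Y)\widehat h .
\end{multline*}
By \eqref{e4.4} the first term vanishes unless $|\xi_1'|\gtrsim\eps^{-2}$, so it is negligible. The function $e^{-s}\gamma$ and its derivatives in $\zeta'$ are $O(e^{-s}\nu\ell)=O(\eps\rho)$. So the other terms are $O(\nu)$ in $L^2$. This proves (B1).

\smallskip
For (B2), apply Lemma~\ref{le3.4} with $\Lambda_1=\eps e^{2s}$, $\Lambda_2=0$ and $\Lambda_3=\eps^2\lambda$, noting that $A_1\lesssim e^{-|s|}$, $A_2=e^s\lesssim\eps\rho$ and $A_3\lesssim1$. Also $\det A(s_0)/\det R=\nu^{-4}$, which is \eqref{e3.6} with $n=5$.

For (B4), we have $\det A(s_1)=1$ and $(\det R)^{1/2}=\nu$. The left side is therefore a constant multiple of
\[
\nu^2\Big|\iint e^{i\Phi}\,\theta(E')\,\widehat{h_0}(\zeta')\,dE'\,d\zeta'\Big|,\qquad\Phi=-tE^2+S+Rz\cdot\zeta' .
\]
Fix $\xi_2'$, and insert a smooth cutoff to $|\xi_1'|<\eps^{-1/4}$, which causes a negligible error. On the resulting box, for $|s-s_1|\le1$, formulas \eqref{e4.5} and \eqref{e4.6} give
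\begin{gather*}
\Phi_{E'E'}=-\eps^2\lambda T(1+o(1)),\qquad\Phi_{\eta'\eta'}=-\eps^4\lambda\big(\tfrac1{16}+o(1)\big),\qquad\Phi_{\xi_1'\xi_1'}=-\lambda\ell^2\big(\tfrac12+o(1)\big),\\
\Phi_{E'\eta'}=O(\eps^3\lambda),\qquad|\Phi_{E'\xi_1'}|+|\Phi_{\eta'\xi_1'}|=o(\eps^4\lambda).
\end{gather*}
Here $\ell\sim\eps^2$. Since $T\to\infty$, each off-diagonal entry is $o(1)$ times the geometric mean of the two corresponding diagonal entries. Hence $\nabla^2\Phi\le-c\eps^4\lambda I$ in the variables $(E',\eta',\xi_1')$. All derivatives of $\Phi$ of order at least two are $O(\lambda)$. Lemma~\ref{le2.1}, with $K\sim\eps^{-4}$, shows that the left side of (B4) is $\lessapprox\nu^2\lambda^{-3/2}\le\lambda^{1/2}$. The proof of Theorem~\ref{th1.1} is complete. \hfill$\Box$

\section{Proof of Theorem~\ref{th1.2}}

Let $d_r=\dim\g_r$. In this section $k=d_r$ if $J_\mu$ has constant rank for $\mu\neq0$, and $k=1$ otherwise. For a bounded function $\chi$ on $\g_r^*$, let $\chi(U)$ be the corresponding Fourier multiplier in the variable $x_r$. Since $\g_r$ is central, $\chi(U)$ commutes with left and right convolutions.

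At time $t$ the Schr\"odinger kernel lives in a ball of radius about $t$, where $x_r$ can be as large as $t^r$. We shall show that, for most central frequencies, $k$ coordinates of $x_r$ have size only about $t^{r-1}$.

\subsection{An inequality for horizontal paths}

\begin{lemma}\label{le5.1}
There are linearly independent $\mu_1,\dots,\mu_k\in\g_r^*$ and a Borel function $w:\g_r^*\to[0,\infty]$, homogeneous of degree $-1$, with the following properties.
\begin{itemize}
\item[(i)] For all $W>0$, $\int_{\{w\ge W\}}(1+\|\mu\|)^{-d_r}\,d\mu\le CW^{-k}$.
\item[(ii)] If $w(\mu)<\infty$ and $1\le i\le k$, there are linear maps $R$ on $\g_{r-1}^*$ and $S$ on $\g_1$ with
\[
J_{\mu_i}=RJ_\mu+J_\mu S,\qquad\|R\|+\|S\|\le Cw(\mu).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We first arrange (i) together with the following bound for the exterior powers of $J_\mu$, in the Hilbert--Schmidt norm:
\begin{equation}\label{e5.1}
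\|\partial_{\mu_i}\textstyle\bigwedge^jJ_\mu\|\le Cw(\mu)\,\|\bigwedge^jJ_\mu\|\qquad\text{for all $j$, whenever $w(\mu)<\infty$}.
\end{equation}
In the constant rank case take any basis $\mu_i$ and $w(\mu)=\|\mu\|^{-1}$. Each $\bigwedge^jJ_\mu$ vanishes either everywhere or nowhere on the unit sphere, so \eqref{e5.1} follows by homogeneity. Property (i) is clear.

Otherwise take any $\mu_1\ne0$. Fix orthonormal bases, and let $P$ run over those minors of $J_\mu$ that are nonzero polynomials in $\mu$. Put $w=\sum_P|\partial_{\mu_1}P|/|P|$, with $w=\infty$ where some $P$ vanishes. Then \eqref{e5.1} holds. On almost every line $\tau\mapsto\mu+\tau\mu_1$, factoring each $P$ gives $w\le\sum_l|\tau-\tau_l|^{-1}$ with a bounded number of complex roots $\tau_l$. So $\{w\ge W\}$ meets the line in a set of measure $O(1/W)$, and Fubini's theorem gives (i).

Now fix $\mu$ and $i$. Choose orthonormal bases in which $J_\mu$ is diagonal, with entries $\sigma_1\ge\dots\ge\sigma_l>0$ and $\sigma_j=0$ for $j>l$. Let $(b_{pq})$ be the matrix of $J_{\mu_i}$. By \eqref{e5.1}, the $\mu_i$-derivative at $\mu$ of every $j\times j$ minor is at most $Cw\sigma_1\cdots\sigma_j$ in modulus.

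For the leading minor of size $j\le l$ this derivative is $\sigma_1\cdots\sigma_j\sum_{p\le j}b_{pp}/\sigma_p$. Taking differences gives $|b_{jj}|\le Cw\sigma_j$. For any other entry $(p,q)$, let $j=\min(p,q,l+1)$. The minor with rows $1,\dots,j-1,p$ and columns $1,\dots,j-1,q$ has derivative $\sigma_1\cdots\sigma_{j-1}b_{pq}$. Thus in all cases
\[
|b_{pq}|\le Cw(\mu)\max(\sigma_p,\sigma_q).
\]
Put $R_{pq}=b_{pq}/\sigma_q$ if $q\le\min(p,l)$, and $S_{pq}=b_{pq}/\sigma_p$ if $p<q$ and $p\le l$. Let all other entries be zero. This gives (ii).
\end{proof}

\begin{lemma}\label{le5.2}
Let $\gamma=(\gamma_1,\dots,\gamma_r)$ be a horizontal path of length $\ell$ from the identity to $x$. Suppose that $w(\mu)<\infty$ and that $\|J_\mu\gamma_1\|\le\eta$ along the whole path. Then
\[
|\mu_i(x_r)|\le Cw(\mu)\,\eta\,\ell^{r-1},\qquad1\le i\le k .
\]
\end{lemma}

\begin{proof}
Parametrise $\gamma$ by length and let $v=\dot\gamma_1$. By the Chen--Strichartz formula \cite{St}, there is a fixed multilinear Lie polynomial $P$ with
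\[
x_r=\int_{0<\sigma_1<\dots<\sigma_r<\ell}P\big(v(\sigma_1),\dots,v(\sigma_r)\big)\,d\sigma .
\]
We claim that, for $a_1,\dots,a_r\in\g_1$,
\begin{equation}\label{e5.2}
\mu_i\big(P(a_1,\dots,a_r)\big)=\sum_{j=1}^r\langle J_\mu a_j,P_j\rangle,
\end{equation}
where $P_j$ is a $\g_{r-1}$-valued multilinear function of the variables other than $a_j$, of norm at most $Cw(\mu)$.

Indeed, $P$ is a linear combination of terms $[a_l,Y]$, with $Y$ a bracket of the other variables. By Lemma~\ref{le5.1},
\[
\mu_i([a_l,Y])=\langle J_\mu a_l,R^*Y\rangle-\mu\big((\ad Y)Sa_l\big).
\]
By the Jacobi identity, $\ad Y$ is a linear combination of products of the $\ad a_j$, $j\ne l$, each occurring once. So the last term is a combination of terms $\mu([a_j,Y'])=\langle J_\mu a_j,Y'\rangle$, where $Y'$ contains $Sa_l$ and does not contain $a_j$. This proves \eqref{e5.2}.

Insert \eqref{e5.2} in the integral, and in the $j$th term integrate first in $\sigma_j$. With $\sigma_0=0$ and $\sigma_{r+1}=\ell$, this produces $J_\mu(\gamma_1(\sigma_{j+1})-\gamma_1(\sigma_{j-1}))$, whose norm is at most $2\eta$. The remaining integrations contribute at most $Cw(\mu)\ell^{r-1}$.
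\end{proof}

\subsection{Localisation of the Schr\"odinger kernel}
Let $\mathcal K_\tau$ be the kernel of $\phi(L)e^{i\tau L}$. Fix $\psi\in C_c^\infty(0,\infty)$ with $0\le\psi\le1$ and $\psi=1$ on $\supp\phi$. Then $\|\mathcal K_\tau\|_2=\|K_\phi\|_2$ and $\mathcal K_\tau=K_\psi*\mathcal K_\tau*K_\psi$. By (K1) and Young's inequality,
\begin{equation}\label{e5.3}
\sup_{\tau\in\R}\|\mathcal D\,\mathcal K_\tau\|_2<\infty
\end{equation}
for every product $\mathcal D$ of left- and right-invariant vector fields. For $Y\in\g_{r-1}$, the left- and right-invariant fields defined by $Y$ differ by the derivative in the direction $[x_1,Y]\in\g_r$. After a Fourier transform in $x_r$, denoted by a tilde, this difference is multiplication by $i\langle J_\mu x_1,Y\rangle$. Hence, for every $N$,
\begin{equation}\label{e5.4}
\sup_{\tau\in\R}\big\|\,\|J_\mu x_1\|^N\,\widetilde{\mathcal K}_\tau\big\|_2<\infty .
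\end{equation}

Fix $0<\delta<1$ and let $t\ge2$ be an integer. In this section, \emph{negligible} means $O(t^{-N})$ for every $N$. Let $\chi\ge0$ be a function in $C_c^\infty(\g_r^*)$ whose translates by $\Z^{d_r}$ sum to $1$, and put $\chi_n(\mu)=\chi(t\mu-n)$.

\begin{lemma}\label{le5.3}
Let $|\tau|\le t$ and $\|n\|\le t^{1+\delta}$, and let $\mu_0\in\supp\chi_n$ satisfy $w(\mu_0)<\infty$. Then the $L^2$ norm of $\chi_n(U)\mathcal K_\tau$ outside the set
\[
\big\{x:\ |\mu_i(x_r)|\le C(1+w(\mu_0))\,t^{r-1+(r+1)\delta}\ \text{ for }1\le i\le k\big\}
\]
is negligible, uniformly in $\tau$, $n$ and $\mu_0$.
\end{lemma}

\begin{proof}
Let $v_j=\chi_n(U)\mathcal K_{j\tau/t}$ for $0\le j\le t$. Then $v_{j+1}=v_j*\kappa$, where $\kappa$ is the kernel of $\psi(L)e^{i\tau L/t}$. Convolution with $\kappa$ is a contraction on $L^2$, and by (K1) the kernel $\kappa$ lies in a bounded subset of $\mathcal S(G)$. With a large constant $C_1$, put
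\[
B=\{|x|<t^\delta\},\qquad\mathcal C=\{x\in\g_r:\|x\|\le t^{1+\delta}\},\qquad\Sigma=\{\|J_{\mu_0}x_1\|<C_1t^{2\delta}\}.
\]
Define $\Omega_0=\mathcal CB$ and $\Omega_{j+1}=(\Omega_jB)\cap\Sigma$. Since $\|\mu_0\|\lesssim t^\delta$, we also have $\Omega_0\subset\Sigma$. Let $\epsilon_j$ be the $L^2$ norm of $v_j$ outside $\Omega_j$.

The function $v_0$ is the convolution in $x_r$ of $K_\phi$ with a function of modulus $t^{-d_r}|\check\chi(\cdot/t)|$. So $\epsilon_0$ is negligible. Next,
\[
v_{j+1}=(\mathbf 1_{\Omega_j}v_j)*(\mathbf 1_B\kappa)+(\mathbf 1_{\Omega_j}v_j)*(\mathbf 1_{B^c}\kappa)+(\mathbf 1_{\Omega_j^c}v_j)*\kappa .
\]
The first term vanishes outside $\Omega_jB$, the second is negligible in $L^2$, and the third has norm at most $\epsilon_j$.

The set $\Omega_jB\setminus\Sigma$ is contained in $\{\|x_1\|\le2t^{1+\delta}\}\setminus\Sigma$, which is defined by conditions on $x_1$ alone. On the latter set $\|J_\mu x_1\|\ge t^{2\delta}$ for all $\mu\in\supp\chi_n$, because $\|\mu-\mu_0\|\lesssim1/t$ and $C_1$ is large. By \eqref{e5.4} and Plancherel's theorem in $x_r$, the norm of $v_{j+1}$ there is negligible. Thus $\epsilon_{j+1}\le\epsilon_j+O(t^{-N})$ uniformly in $j$, and $\epsilon_t$ is negligible.

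A point of $\Omega_t$ has the form $z\,b_0b_1\cdots b_t$, where $z\in\mathcal C$, $b_j\in B$, and every partial product $b_0\cdots b_j$ lies in $\Sigma$. Join the identity and the successive partial products by horizontal arcs of length less than $t^\delta$. The resulting path has length at most $2t^{1+\delta}$, and $\|J_{\mu_0}\gamma_1\|\lesssim t^{2\delta}$ along it. Now apply Lemma~\ref{le5.2}. The factor $z$ changes $x_r$ by at most $t^{1+\delta}\le t^{r-1+\delta}$. So $\Omega_t$ is contained in the set in the statement.
\end{proof}

The frequencies with large $w$ carry little mass.

\begin{lemma}\label{le5.4}
Let $\Pi_W=\mathbf 1_{\{w\ge W\}}(U)$ for $W\ge0$. If $F$ is bounded and supported in $\supp\phi$, then
\[
\|\Pi_WK_F\|_2\le C(1+W)^{-k/2}\|F\|_{L^2(\R)}.
\]
\end{lemma}

\begin{proof}
Let $p_1\in\mathcal S(G)$ be the kernel of $e^{-L}$, and let $E_L$ be the spectral resolution of $L$. Since $\Pi_W$ commutes with $L$, for every bounded $F$ with compact support we have
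\[
\|\Pi_WK_F\|_2^2=\int|F(v)|^2\,d\sigma_W(v),\qquad d\sigma_W(v)=e^{2v}\,d\langle E_L(v)\Pi_Wp_1,\Pi_Wp_1\rangle .
\]
For $1\le a\le2$, $K_F=a^QK_{F(a^2\cdot)}\circ\delta_a$. By the homogeneity of $w$,
\[
\|\Pi_WK_F\|_2^2=a^Q\|\Pi_{a^rW}K_{F(a^2\cdot)}\|_2^2\le2^Q\int|F(a^2v)|^2\,d\sigma_W(v).
\]
Only $v$ in a fixed compact subset of $(0,\infty)$ contribute. Averaging over $a\in[1,2]$ therefore gives $\|\Pi_WK_F\|_2^2\le C\|F\|_2^2\,\|\Pi_Wp_1\|_2^2$. As $p_1$ is a Schwartz function, Lemma~\ref{le5.1}(i) gives $\|\Pi_Wp_1\|_2^2\le C(1+W)^{-k}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{prop}\label{pr5.5}
For every $\alpha>(Q-k)/2$ there is $\delta>0$ such that, for all $F$ supported in $[1/2,2]$,
\[
\int_G|K_F(x)|(1+|x|)^\delta\,dx\le C\|F\|_{W^{\alpha,2}} .
\]
\end{prop}

\begin{proof}
By a Littlewood--Paley decomposition, $F=\sum_t\phi F_t$ over $t=2,4,8,\dots$, where $\supp\widehat{F_t}\subset[-t,t]$ and $\|F_t\|_2\lesssim t^{-\alpha}\|F\|_{W^{\alpha,2}}$. Fix $t$, normalise $\|F_t\|_2=1$, and let
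\[
K=K_{\phi F_t}=\frac1{2\pi}\int_{-t}^t\widehat{F_t}(\tau)\,\mathcal K_\tau\,d\tau .
\]
Since $\|\widehat{F_t}\|_1\lesssim t^{1/2}$, negligible bounds for $\mathcal K_\tau$ pass to $K$. It suffices to show that, for each $0<\delta<1$,
\begin{equation}\label{e5.5}
\int_G|K|(1+|x|)^\delta\,dx\lesssim t^{(Q-k)/2+C_0\delta},
\end{equation}
with $C_0$ independent of $\delta$. We can then take $\delta$ small and sum over $t$.

Let $\mathcal B=\{|x|\le t^{1+\delta}\}$. By (K2), $\|(1+|x|)^a\mathcal K_\tau\|_2\lesssim t^{a+1}$ for $|\tau|\le t$. Taking $a$ large and using the Cauchy--Schwarz inequality, we see that the complement of $\mathcal B$ makes a negligible contribution to \eqref{e5.5}. By \eqref{e5.3}, applied to central derivatives, the sum of the $\chi_n(U)K$ with $\|n\|>t^{1+\delta}$ is negligible in $L^2$, and hence in $L^1(\mathcal B)$.

There remain $O(t^{2d_r})$ indices $n$. Let $w_n$ be the infimum of $w$ on $\supp\chi_n$, and let $W(n)$ be the largest of the numbers $1,2,4,\dots,t$ that does not exceed $\max(1,w_n)$. Put
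\[
K^W=\sum_{W(n)=W}\chi_n(U)K,\qquad\mathcal B_W=\Big\{x\in\mathcal B:\ \max_i|\mu_i(x_r)|\le C_2Wt^{r-1+(r+1)\delta}\Big\},
\]
with $C_2$ large. If $W=t$, then $\mathcal B_W=\mathcal B$. If $W(n)=W<t$, then $\supp\chi_n$ contains a point with $w<2W$. So by Lemma~\ref{le5.3} the norm of $K^W$ on $\mathcal B\setminus\mathcal B_W$ is negligible in all cases.

For $W\ge2$, the multiplier defining $K^W$ lies between $0$ and $\mathbf 1_{\{w\ge W\}}$. For $W=1$ it lies between $0$ and $1$. Lemma~\ref{le5.4} gives $\|K^W\|_2\lesssim W^{-k/2}$. On the other hand $|\mathcal B_W|\lesssim W^kt^{Q-k+C\delta}$. Therefore
\[
\|K^W\|_{L^1(\mathcal B_W)}\le|\mathcal B_W|^{1/2}\|K^W\|_2\lesssim t^{(Q-k+C\delta)/2}.
\]
There are $O(\log t)$ values of $W$, and the weight is $O(t^{2\delta})$ on $\mathcal B$. This proves \eqref{e5.5}.
\end{proof}

For $F$ as in Proposition~\ref{pr5.5} we have $K_F=K_\phi*K_F=K_F*K_\phi$. So the left- and right-invariant derivatives of $K_F$ are also bounded in $L^1$ by $C\|F\|_{W^{\alpha,2}}$. Given a general multiplier, apply these bounds to its rescaled dyadic pieces. As in \cite{Ch,MaMe}, they yield H\"ormander's integral condition for the kernel. The Calder\'on--Zygmund theorem \cite{CW} then gives the weak type $(1,1)$ and $L^p$ bounds for $\alpha>(Q-k)/2$.

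For \eqref{S}, dilation reduces us to $t=\pm1$. Decompose $(1+v)^{-\alpha}e^{\pm iv}$ dyadically for $v\ge1$. The remaining piece near $0$ has an integrable kernel by (K1). The piece at $v\sim2^j$ has norm $O(2^{-j\alpha})$ on $L^2$. By Proposition~\ref{pr5.5}, it has norm $O(2^{j(\beta-\alpha)})$ on $L^1$ and $L^\infty$ for every $\beta>(Q-k)/2$. By interpolation, the $L^p$ norms are summable when $\alpha>(Q-k)|1/2-1/p|$. The proof of Theorem~\ref{th1.2} is complete. \hfill$\Box$

\section{Application: the three-torus and Hopf manifolds}

The cutting and pasting in Section 4 is needed only to reach the exact value $Q$. A single closed curve with a dilation as its return map already forces half of that loss. We give two explicit families.

The first is on $(\R/2\pi\Z)^3$, with coordinates $(s,x,y)$. For $k\ge1$ let $L=\sum_{j=0}^2X_j^*X_j$, where
\begin{equation}\label{e6.1}
X_0=\partial_s+\sin x\,\partial_x+(k+1)\sin y\,\partial_y,\qquad X_1=\partial_x,\qquad X_2=(\sin x)^k\partial_y .
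\end{equation}
Here $d=3$ and $Q=k+3$.

For the second, let $N$ be any stratified group, with a basis $X_j$ of its first layer. Let $G=\R\times N$, with points $(x_0,z)$ and homogeneous dimension $Q$. The \emph{Hopf manifold} $M$ is the quotient of $G\setminus\{0\}$ by the powers of $\delta_2$. It is diffeomorphic to $S^1\times S^{d-1}$, and we give it any smooth positive measure. Let $\varrho$ be a smooth positive function on $G\setminus\{0\}$, homogeneous of degree one, which equals $x_0$ near the ray $\{x_0>0,\ z=0\}$. The fields
\begin{equation}\label{e6.2}
\varrho\,\partial_{x_0},\qquad\varrho X_j
\end{equation}
descend to $M$ and define an equiregular sub-Laplacian whose tangent cones are all $G$.

\begin{thm}
For the sub-Laplacians defined by \eqref{e6.1} or \eqref{e6.2}, we have $\varsigma_\infty(L)\ge(Q+1)/4$, and \eqref{S} with $1<p<\infty$ requires $\alpha\ge\frac{Q+1}2\,|1/2-1/p|$.
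\end{thm}

\begin{proof}
For \eqref{e6.1} take
\[
\Theta(s,Z)=(s,\,2\arctan Z_1,\,2\arctan Z_2),\qquad A(s)=\diag(e^s,e^{(k+1)s}).
\]
For \eqref{e6.2} take $\Theta(s,Z)=\delta_{e^{-s}}(1,Z)$, and let $A(s)$ be the dilation of $N$ by $e^s$. In both cases $\Theta$ is a periodic tube and $\det A(s)=e^{(Q-1)s}$. In the moving coordinates the first field is $\pm\partial_s$. The others are fields $Y_j$ such that $e^sY_j$ has coefficients bounded with all derivatives for $s\le1$ and bounded $z$.

Let $h\in C_c^\infty(\R^{d-1})$ have norm one in $L^2$ and be supported so near $0$ that $|A(s)z|<r_0/2$ on its support for $s\le1$. Put
\[
e^{-2s_0}=\nu,\qquad s_1=0,\qquad\Psi_E(s,z)=e^{iE(s-s_0)}h(z).
\]
Then $\|(\cL-E^2)\Psi_E(s)\|_2\lesssim e^{-2s}\lesssim\nu$, so (B1) holds. Condition (B2) holds by the choice of support, and (B4) follows from Lemma~\ref{le2.1} in the variable $E'$. Finally $(\det A(s_0))^{1/2}=\nu^{-(Q-1)/4}$, which gives (B3) with $n=(Q+1)/2$. Apply Proposition~\ref{pr3.3}.
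\end{proof}

Thus the threshold is unbounded in dimension three even for vector fields whose coefficients are trigonometric polynomials. If $N$ is a filiform group of dimension $d-1$, then $Q=2+(d-1)(d-2)/2$. Since every equiregular structure has $Q\le1+d(d-1)/2$, the supremum of $\varsigma_\infty(L)$ over equiregular sub-Laplacians on closed $d$-manifolds is of order $d^2$.

\end{document}
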